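# Lowness for randomness and traces: an exact criterion and sharp thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kjos-Hanssen characterized the low for random sets by conditions involving positive measure, and asked for a characterization in terms of traces or domination. We give an exact criterion by an exponential moment of the trace sizes, and we determine the thresholds for pointwise bounds. Every low for random set is $\varepsilon\log n$-jump traceable for every $\varepsilon>0$. Jump traceability with bound $c\log n/\log\log^* n$ implies lowness for randomness if and only if $c<1$. It follows that no family of order functions characterizes lowness for randomness. For LR-reducibility, no trace bound is even sufficient. In particular, $\le_{SJT}$ does not imply $\le_{LR}$, which answers a question of Nies.

## 1. Introduction

Write $A\le_{LR}B$ if every real that is Martin-Löf random relative to $B$ is Martin-Löf random relative to $A$. The set $A$ is *low for random* if $A\le_{LR}\emptyset$.

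Kjos-Hanssen [KH] proved that $A\le_{LR}B$ iff every $\Pi^0_1(A)$ class of positive measure has a $\Pi^0_1(B)$ subclass of positive measure. From this he characterized lowness for randomness by domination on sets of positive measure. He also showed that $B$ is *positive-measure dominating* iff $0'\le_{LR}B$. He left open whether measure can be replaced by pure domination or tracing, as it can for Schnorr randomness.

A *trace* for a partial function $\psi$ is a uniformly c.e. sequence $(T_n)$ of finite sets with $\psi(n)\in T_n$ whenever $\psi(n)$ is defined. For a real-valued function $h$, the set $A$ is *$h$-jump traceable* ($h$-JT) if every $A$-partial computable function has a trace with $|T_n|\le h(n)$ for almost all $n$. An *order* is a computable, nondecreasing, unbounded function $\omega\to\omega\setminus\{0\}$. For orders, "almost all" is equivalent to "all", so this is the usual notion.

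Logarithms are to base 2. Put $t_0=1$, $t_{i+1}=2^{t_i}$, and $\log^*n=\min\{i:n\le t_i\}$.

### Previous results

Kjos-Hanssen, Miller and Solomon [KMS] characterized $\le_{LR}$ by prefix-free complexity $K$, and showed that positive-measure domination equals uniform almost everywhere domination. To my knowledge, the best results on traces are the following.

* **Necessary bounds.** Hölzl, Kräling and Merkle [HKM] characterized the low for random sets by traces of size $O(g(n)-K(n))$, for Solovay functions $g$. This gives traces of size $O(\log n)$, with a multiplicative constant depending on the set.
* **A limit on necessary bounds.** Turetsky [T] built a c.e. low for random set that is not $h$-JT for any order $h$ satisfying $\sum_n2^{-dh(n)}=\infty$ for all $d>0$.
* **Sufficient bounds.** Cholak, Downey and Greenberg [CDG] showed that, for c.e. sets, jump traceability at a small multiple of $\sqrt{\log n}$ implies lowness for randomness. Downey and Greenberg [DG] showed that a sufficiently slow order works for all sets.
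* **A limit on sufficient bounds.** Barmpalias, Downey and Greenberg [BDG] showed that being $h$-JT for all orders with $\sum 1/h(n)<\infty$ does not imply lowness for randomness.

These results leave open whether some family of orders characterizes lowness for randomness; see the introduction of [DGT].

In the relative setting, $A\le_{SJT}B$ means that the universal $A$-partial computable function $J^A$ has a $B$-c.e. trace bounded by $h$, for every order $h$; see [GNT]. Nies asked whether $\le_{SJT}$ implies $\le_{LR}$ [OP, Problem 2.2].

### New results

**Theorem 1.** *Fix a real $\lambda>1$. A set $A$ is low for random iff, for every order $h$ with $\sum_n2^{-h(n)}<\infty$, every $A$-partial computable function has a trace with*
$$\sum_n\lambda^{|T_n|}\,2^{-h(n)}<\infty .$$

The new direction is the forward one, which holds for every computable $h$ with $\sum 2^{-h(n)}<\infty$. By the coding theorem it gives, for each $\varepsilon>0$, a trace with
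$$|T_n|\le\varepsilon\,(h(n)-K(n))+O(1).$$
So the multiplicative constant of [HKM] can be made arbitrarily small, independently of $A$.

**Theorem 2.** *Let $f:\omega\to[1,\infty)$ be computable and nondecreasing, and let $h_f(n)=\log n/f(n)$.*

*(a) If $\sum_i2^{-f(t_i)}<\infty$, then every $h_f$-JT set is low for random.*

*(b) If $\sum_i2^{-f(t_i)}=\infty$ and $f(n)=O(\log^*n)$, then some c.e. $h_f$-JT set is not low for random.*

**Corollary 3.**

*(a) For an order $h$, every low for random set is $h$-JT iff $\liminf_n h(n)/\log n>0$.*

*(b) For $c>0$, every $(c\log n/\log\log^*n)$-JT set is low for random iff $c<1$.*

*(c) There are c.e. sets $A,B$ such that $B$ is low for random, $A$ is not, and $A$ is $h$-JT for every order $h$ for which $B$ is. Hence there is no family $\mathcal H$ of orders for which lowness for randomness is equivalent to being $h$-JT for all $h\in\mathcal H$, or to being $h$-JT for some $h\in\mathcal H$.*

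**Corollary 4.** *Let $B\le_T0'$.*

*(a) $B$ is positive-measure dominating iff, for every $B$-computable order $h$ with $\sum2^{-h(n)}<\infty$, every $0'$-partial computable function has a $B$-c.e. trace with $\sum_n2^{|T_n|-h(n)}<\infty$.*

*(b) Consider the condition that every $0'$-partial computable function has a $B$-c.e. trace eventually bounded by $h$. It is necessary for positive-measure domination when $h=\varepsilon\log n$ with $\varepsilon>0$. It is sufficient when $h=c\log n/\log\log^*n$ with $c<1$. It is not sufficient when $c=1$, even for c.e. $B$.*

**Theorem 5.** *Let $H:\omega\to\omega\setminus\{0\}$ be nondecreasing and unbounded, not necessarily computable. There are sets $A\not\le_{LR}B$ such that $J^A$ has a $B$-c.e. trace bounded by $H$. In particular, $\le_{SJT}$ does not imply $\le_{LR}$.*

These results concern the tracing part of Kjos-Hanssen's question. We make no claim about characterizations by domination alone.

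## 2. Preliminaries

We use the following published facts, all of which relativize.

1. Lowness for randomness is equivalent to $K$-triviality, and to lowness for $K$, that is, $K\le K^A+O(1)$. Such sets are $\Delta^0_2$ (Nies, Hirschfeldt, Chaitin; see [N]).
2. *Coding theorem.* A nonnegative, lower semicomputable, summable function is $O(2^{-K})$.
3. There is an order $g$ that is a *Solovay function*: $K\le g+O(1)$ everywhere, and $g\le K+O(1)$ on an infinite set. For such $g$, a set $A$ is $K$-trivial iff $K(A\upharpoonright n)\le g(n)+O(1)$ [BDNM].
4. $A\le_{LR}B$ iff $K^B\le K^A+O(1)$ [KMS].

Fix $g$ as in fact 3 and put $w(\ell)=2^{-g(\ell)}$. After adding a constant to $g$, we may assume $\sum_\ell w(\ell)<1$. Write $w(I)=\sum_{\ell\in I}w(\ell)$. For a set $S$ of binary strings, put
$$\|S\|=\sum_{\sigma\in S}w(|\sigma|).$$
A *tree* is a set of strings closed under prefixes.

**Lemma 6.**

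*(a) If $d:\omega\to\omega$ is computable and $\sum_\ell d(\ell)w(\ell)<\infty$, then $\liminf d<\infty$.*

*(b) $A$ is low for random iff some c.e. set $S$ with $\|S\|<\infty$ contains every initial segment of $A$. In that case $S$ may be taken to be a tree.*

*Proof.* (a) We have $dw=O(2^{-K})$, and $2^{-K}=O(w)$ on an infinite set.

(b) Suppose $K(A\upharpoonright n)\le g(n)+b$ for all $n$. Let $S$ consist of the strings all of whose prefixes $\sigma$ satisfy $K(\sigma)\le g(|\sigma|)+b$. Then $\|S\|\le2^b$. Conversely, given $S$, fact 2 yields $K(\sigma)\le g(|\sigma|)+O(1)$ on $S$. Now apply facts 3 and 1. ∎

## 3. Proof of Theorem 1

For the backward direction, take $h=g$ and trace $n\mapsto A\upharpoonright n$. Then $S=\{\sigma:\sigma\in T_{|\sigma|}\}$ has $\|S\|<\infty$, and Lemma 6(b) applies.

The forward direction uses nested attempts, in the spirit of the decanter and golden run methods (see [N]). The geometrically growing quotas are analogous to the thresholds in [T].

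Let $A$ be low for random and put $a_n=2^{-h(n)}$. We may assume that $\lambda$ is an integer. Fix a tree $S$ as in Lemma 6(b), with enumeration $(S_t)$, and a computable approximation $(A_t)$ of $A$. Let $\alpha_s=A_t\upharpoonright s$ for the least $t\ge s$ with $A_t\upharpoonright s\in S_t$. Thus $\alpha_s\in S$ has length $s$, and each initial segment of $A$ is a prefix of almost all $\alpha_s$.

Present the function $\psi$ to be traced by a c.e. set of axioms $(\sigma,n,y)$. Here $\psi(n)=y$ iff some axiom $(\sigma,n,y)$ has $\sigma\prec A$. Axioms with the same input and different values have incomparable strings. We may assume that there is at least one axiom. Fix a computable list in which each axiom occurs infinitely often.

### Construction

We create *runs*, numbered $r=0,1,\dots$ in order of creation. Each run builds its own sets $T_n$, initially empty. It reads the list of axioms from the beginning and has at most one open *test*. When run $r$ *acts* at stage $t$, it does the following.

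1. If it has no open test, it reads its next axiom $(\sigma,n,y)$. If $\sigma\preceq\alpha_t$ and $y\notin T_n$, it opens a test of this axiom, with start $s=t$ and quota
$$q=2^{-r}a_n\lambda^{|T_n|}.$$
Otherwise its action ends.
2. It examines its open test, whether new or old.
   * If $\sigma\not\preceq\alpha_t$, the test is closed as *aborted*.
   * Otherwise, if $w([s,t])>q$, the test is closed as *successful* and $y$ enters $T_n$.
   * Otherwise the run *waits* on this test.

Runs occupy levels $0,1,2,\dots$, with at most one run per level. At stage $t$, the runs at levels $0,\dots,t$ act in turn. A new run is created whenever the level reached is empty. As soon as a run acts without waiting, all runs at greater levels are discarded and the stage ends.

Let $d(t)$ be the number of runs that wait at stage $t$. This function is computable.

### Verification

For a test $\theta$, write $\sigma_\theta$ for its string and $q_\theta$ for its quota. Let $I_\theta$ be the interval of stages at which its run waits on it or it succeeds. Then:

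* $\sigma_\theta\preceq\alpha_t$ for every $t\in I_\theta$;
* the stages spent waiting on $\theta$ have total weight at most $q_\theta$;
* if $\theta$ succeeds, then $w(I_\theta)>q_\theta$.

Call $\theta$ *refuted* if its run acts at some stage $u(\theta)$ after $I_\theta$ with $\sigma_\theta\not\preceq\alpha_{u(\theta)}$. Every aborted test is refuted. We claim that
$$\sum_{\theta\text{ refuted}}w(I_\theta)\le\|S\|.\tag{1}$$

Fix $\ell$. The refuted tests with $\ell\in I_\theta$ lie at distinct levels. Assign to each the string $\beta_\theta=\alpha_{u(\theta)}\upharpoonright\ell\in S$. It does not extend $\sigma_\theta$.

Let $\theta,\theta'$ be two of these tests, with $\theta$ at the smaller level. The run of $\theta'$ acts at both $\ell$ and $u(\theta')$, so it is not discarded in between. Hence the run of $\theta$ waits on $\theta$ throughout $[\ell,u(\theta')]$. Since $|\sigma_\theta|\le\ell$, it follows that $\beta_{\theta'}$ extends $\sigma_\theta$. Thus $\beta_\theta\ne\beta_{\theta'}$.

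So the number of refuted tests with $\ell\in I_\theta$ is at most the number of strings of length $\ell$ in $S$. This proves (1).

Next fix a run $r$ and an input $n$. Let $\theta_0,\theta_1,\dots$ be the tests of this run on input $n$ that are never aborted, in order. Every one that has a successor is successful, so $q_{\theta_k}=2^{-r}a_n\lambda^k$.

If $\theta_{k+1}$ exists, its value differs from that of $\theta_k$, so their strings are incomparable. The stage at which $\theta_{k+1}$ opens therefore refutes $\theta_k$. Moreover $q_{\theta_{k+1}}=\lambda q_{\theta_k}<\lambda w(I_{\theta_k})$. Summing and using (1), we get
$$\sum_{\theta\text{ not aborted}}q_\theta\le2\sum_na_n+\lambda\|S\|<\infty.\tag{2}$$

The total weight of waiting stages is bounded by (1) for aborted tests and by (2) for all others. Thus $\sum_td(t)w(t)<\infty$. By Lemma 6(a), $j=\liminf d$ is finite.

From some stage on, a single run $r$ occupies level $j$ and acts at every stage. Infinitely often it does not wait. So it closes each of its tests and reads each axiom infinitely often.

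Suppose $(\sigma,n,y)$ is an axiom with $\sigma\prec A$. When the run reads it late enough, either $y\in T_n$ already, or a test opens that cannot be aborted and hence succeeds. So the sets $T_n$ of this run contain the values of $\psi$.

If $|T_n|\ge k\ge1$, the run has a successful test on $n$ with quota $2^{-r}a_n\lambda^{k-1}$. By (2), every $T_n$ is finite and $\sum_na_n\lambda^{|T_n|}<\infty$. ∎

## 4. Proof of Theorem 2(a)

As in the box promotion method [CDG, DG, DGT], one trace produces finitely many candidates for initial segments of $A$, and a second trace tests sets of candidates. We replace the hypercubes of that method by much smaller families.

**Lemma 7.** *Let $|V|=v\ge1$ and let $m,L\ge1$ be integers. There is a family $\mathcal F$ of at most $8v^4L^m$ subsets of $V$ with the following property.*

*Suppose $\emptyset\ne D\subseteq W\subseteq V$ and $|D|\ge|W|/L$. Suppose $\sim$ is a reflexive symmetric relation on $D$ containing at most $|D|^2/m^2$ ordered pairs. Then, for some $F\in\mathcal F$, the set $F\cap W$ consists of exactly $m$ pairwise unrelated elements of $D$.*

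*Proof.* Fix $(W,D,\sim)$ and put $k=|W|$. A uniformly random $m$-tuple from $D$ is pairwise unrelated with probability at least $1-\binom m2/m^2\ge1/2$. Such tuples have distinct entries. Hence $k\ge m$, and at least a fraction $1/(2L^m)$ of the $m$-subsets of $W$ are as required.

Form $F$ by including each element of $V$ independently with probability $m/k$. The most likely value of $|F\cap W|$ is $m$, so this value has probability at least $1/(k+1)\ge1/(2v)$. Conditional on it, $F\cap W$ is a uniformly random $m$-subset of $W$. So $F$ works with probability at least $1/(4vL^m)$.

For each $k\in[m,v]$, draw $8v^3L^m$ such sets independently. A given triple is missed with probability at most $e^{-2v^2}$. Since $\sim$ determines $D$, there are at most $2^{v+v^2}<e^{2v^2}$ triples. Thus some outcome works for all of them. ∎

Such a family can be computed from $V,m,L$ by exhaustive search.

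### Parameters

Let $A$ be $h_f$-JT, where $\sum_i2^{-f(t_i)}<\infty$. Put
$$m_i=t_i+1,\qquad\delta_i=t_i^{-3},\qquad N_i=2/\delta_{i+1}=2^{3t_i+1},\qquad V_i=\{1,\dots,N_i\}^2.$$
Choose computable positive integers $L_i$ with $\sum1/L_i<\infty$ such that, for large $i$,
$$L_i\le\min(2^i,2^{f(t_i)-27}).$$
Let $\mathcal F_i$ be given by Lemma 7 for $V_i,m_i,L_i$. Then $|\mathcal F_i|\le2^{24t_i+11}L_i^{t_i+1}$. For large $i$ it follows that
$$t_{i+1}+|\mathcal F_i|\le\min\big(t_{i+2},\,2^{t_if(t_i)}\big).$$
For these $i$, assign distinct inputs $n(i,F)\in[t_{i+1},t_{i+1}+|\mathcal F_i|)$ to the sets $F\in\mathcal F_i$. Inputs for different $i$ are distinct. Since $f$ is nondecreasing,
$$h_f(n(i,F))\le t_i<m_i.\tag{3}$$

### The two traces

We regard each string $\sigma$ as an edge of length $w(|\sigma|)$. Formally, a *point* is a pair $(\sigma,x)$ with
$$w([0,|\sigma|))<x\le w([0,|\sigma|]).$$
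Its *height* is $x$. Put $(\sigma,x)\le(\tau,y)$ if $\sigma\preceq\tau$ and $x\le y$. A point of height $y$ has exactly one predecessor at each height in $(0,y]$.

An *$i$-point* is a point whose height is a multiple of $1/N_i$. The point $(\sigma,x)$ lies *along* every string or sequence extending $\sigma$.

For $1\le j\le N_i$, define $\psi_0(N_i+j)=\sigma$ if $(\sigma,j/N_i)$ is a point along $A$. This is an $A$-partial computable function. Fix a trace $T^0$ for it that is eventually bounded by $h_f$.

If $\sigma$ is the $k$th element enumerated into $T^0_{N_i+j}$ and $k\le N_i$, give the $i$-point $(\sigma,j/N_i)$ the *$i$-label* $(j,k)\in V_i$. Distinct $i$-points have distinct $i$-labels. Since $h_f(n)\le\log n$, every $i$-point along $A$ receives an $i$-label when $i$ is large.

Define $\psi_1(n(i,F))$ as follows. Go through the $i$-points along $A$ in increasing order, waiting for the $i$-label of each. Output the first label that belongs to $F$. This function is also $A$-partial computable. Fix a trace $T^1$ for it that is eventually bounded by $h_f$.

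Choose $i_0$ such that $\sum_{i\ge i_0}1/L_i\le1/2$ and the preceding statements about large $i$ hold for all $i\ge i_0$. By (3), we may also require
$$|T^1_{n(i,F)}|<m_i\qquad(i\ge i_0,\ F\in\mathcal F_i).\tag{4}$$

For $i\ge i_0$, call a string $\tau$ *$i$-good* if both of the following hold:

* every $i$-point along $\tau$ has an $i$-label;
* for every $F\in\mathcal F_i$ containing one of these labels, the first such label along $\tau$ belongs to $T^1_{n(i,F)}$.

This property is uniformly c.e., passes to prefixes, and holds for all initial segments of $A$. Hence
$$S=\{\tau:\tau\text{ is $i$-good for all $i$ with }i_0\le i\le\max(i_0,|\tau|)\}$$
is a c.e. tree containing every initial segment of $A$. By Lemma 6(b), it suffices to bound $\|R\|$ uniformly over finite trees $R\subseteq S$.

### Bounding the length

Fix $R$, and let $P$ be the set of points whose strings lie in $R$. Let $\mu$ be length measure on $P$, so that $\mu(P)=\|R\|$. The *reach* of $p=(\sigma,x)\in P$ is
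$$\rho(p)=\max\{y-x:(\tau,y)\in P,\ (\tau,y)\ge p\}.$$

Fix $i\ge i_0$ and write $N=N_i$. Let $W$ be the set of $i$-points in $P$ that have an $i$-good string and reach greater than $1/N$. Every $i$-point below a member of $W$ is in $W$. Using labels, we identify $W$ with a subset of $V_i$.

Above each member of $W$ of height $j/N$, choose a chain in $P$ whose heights fill $(j/N,(j+1)/N]$. These chains are pairwise disjoint, so
$$|W|/N\le\|R\|.\tag{5}$$

Now let $p=(\sigma,x)\in P$ have $\rho(p)>2/N=\delta_{i+1}$, and suppose $|\sigma|\ge i$ or $i=i_0$. Follow a chain witnessing $\rho(p)$ up to height $\lceil Nx\rceil/N$. The resulting point $p'$ belongs to $W$, and $\rho(p')\le\rho(p)$. The points $p$ that lead to a given $p'$ lie in a chain of measure $1/N$.

For $i=i_0$, this gives
$$\mu\{p:\rho(p)>\delta_{i_0+1}\}\le|W|/N\le N_{i_0}.\tag{6}$$

For $i>i_0$, put
$$E_i=\{p\in P:\delta_{i+1}<\rho(p)\le\delta_i\},\qquad D=\{p\in W:\rho(p)\le\delta_i\}.$$
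There are fewer than $2^i$ strings of length less than $i$. The edge of each meets $E_i$ in measure at most $\delta_i$. Every other point $p\in E_i$ has $p'\in D$. Therefore
$$\mu(E_i)\le|D|/N+2^i\delta_i.\tag{7}$$

We claim that
$$|D|\le|W|/L_i+2m_i^2N\delta_i.\tag{8}$$

Suppose not. A point at distance $k/N$ below a member of $D$ has reach greater than $(k+1)/N$. So each member of $D$ has at most $N\delta_i$ members of $D$ at or below it. The comparability relation on $D$ therefore contains at most $2N\delta_i|D|\le|D|^2/m_i^2$ ordered pairs.

By Lemma 7, some $F\in\mathcal F_i$ meets $W$ in an antichain of size $m_i$. Let $(\sigma,x)$ belong to this antichain. All $i$-points strictly below it lie in $W\setminus F$. So its label is the first label in $F$ along $\sigma$. As $\sigma$ is $i$-good, that label belongs to $T^1_{n(i,F)}$. Thus $|T^1_{n(i,F)}|\ge m_i$, contradicting (4). This proves (8).

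By (5), (7) and (8),
$$\mu(E_i)\le\|R\|/L_i+(2m_i^2+2^i)\delta_i.$$
Only finitely many points have reach $0$. Summing over $i>i_0$ and adding (6), we obtain
$$\|R\|\le N_{i_0}+\tfrac12\|R\|+\sum_i\frac{2(t_i+1)^2+2^i}{t_i^3}.$$
The series converges, so $\|R\|$ is bounded independently of $R$. ∎

## 5. Proof of Theorem 2(b)

We build a c.e. set $A$ that is not low for $K$. We give short descriptions with oracle $A$, wait for $K$ to respond, and recover some of our weight by changing $A$. A standard exponential potential function decides which changes the trace can afford.

Use the universal functional $J^X(2^e(2x+1))=\Phi_e^X(x)$. At stage $s$, only inputs $n\le s$ converge, and they do so with use at most $s$. Enumerating $u$ can destroy only computations with use greater than $u$.

### Parameters

Put $b_i=t_{2i}$ and $Z_i=[b_i,b_{i+1})$. Compute integers $\lambda_i$ with
$$2^{f(b_{i+1})+1}\le\lambda_i\le2^{f(b_{i+1})+2}.$$
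In this section, set
$$N_i=(2\lambda_i+2)b_i,\qquad r_i=\prod_{k<i}N_k.$$
Since $f=O(\log^*)$, we have $\lambda_i\le2^{O(i)}$. Hence, for large $i$,
$$r_i\le b_{i-1}^2=(\log\log b_i)^2.\tag{9}$$

The sequence $2^{-f(t_i)}$ is nonincreasing and has divergent sum, so $\sum1/\lambda_i=\infty$. Also $(b_i-1)/N_i\ge1/(8\lambda_i)$ for $i\ge1$. We can therefore computably partition $\omega$ into consecutive nonempty finite intervals $G_0,G_1,\dots$ such that
$$r_{\min G_e}\prod_{i\in G_e}(N_i-b_i+1)\le4^{-e}M_e,\qquad\text{where }M_e=\prod_{i\in G_e}N_i.\tag{10}$$

For $n\ge1$, put $p_n=1/(n\lceil\log(n+1)\rceil^2)$. Then $\sum p_n\le2$. We maintain counters $c(n)$, initially $0$, and potentials
$$\Pi_i=\sum_{n\in Z_i}p_n\lambda_i^{c(n)}.$$

### Construction

At any time, *runs* occupy a finite initial segment of the levels $0,1,2,\dots$, one per level. A run at level $i$ tries to carry out $N_i$ successive *trials*, and has exactly one trial open. A trial opened at stage $s$ receives a *marker* $u>s$ larger than all previous markers.

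* If $i=\max G_e$, the marker is called an *$e$-request*. The trial becomes *ready* when we see $2^{-K(u)}>1/M_e$.
* At any other level $i$, the trial becomes *ready* when a level $i+1$ run begun during it is complete.

At stage $s$, suppose first that no open trial is ready. Begin a run at the first empty level $i$ and open its first trial. Record the current value of $\Pi_i$ as this run's *initial potential* $\Pi$.

Otherwise, take the least level $i$ whose open trial is ready, and let $u$ be its marker. Discard all runs at greater levels. Let $Y$ be the set of $n$ for which $J^A(n)$ currently converges with use greater than $u$. We *erase* the trial if all of the following hold.

* **(E1)** Fewer than $b_i$ trials of this run have been erased.
* **(E2)** $Y$ has no element below $b_i$.
* **(E3)** $\sum_{n\in Y\cap Z_i}p_n\lambda_i^{c(n)}\le\Pi/(\lambda_ib_i)$, where $\Pi$ is this run's initial potential.

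To erase the trial, enumerate $u$ into $A$ and add $1$ to $c(n)$ for each $n\in Y\cap Z_i$. If one of the conditions fails, we *keep* the trial and leave $A$ unchanged.

In either case the trial is closed. If it was the $N_i$th trial, the run is *complete* and is removed. Otherwise the run opens its next trial.

### Verification

**Claim 1.** *Level $i$ has at most $r_i$ runs and at most $r_{i+1}$ trials. It eventually has a permanent trial, which is never ready.*

A complete run at level $\min G_e$ would contain $M_e$ distinct $e$-requests that became ready. This contradicts $\sum_u2^{-K(u)}\le1$, so no such run is ever complete.

Consequently, when a level $i+1$ run is removed or discarded, the surrounding level $i$ trial either ends or becomes ready. No run begins while a ready trial is open. So each level $i$ trial contains at most one level $i+1$ run. There is only one run at level $0$, and the bounds follow.

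Suppose all smaller levels have reached permanent trials that are never ready. From then on, level $i$ is refilled whenever it is empty, and any ready trial at level $i$ is closed. Since level $i$ has only finitely many trials, the last assertion follows by induction.

**Claim 2.** *A run at level $i$ at most doubles $\Pi_i$, and keeps at most $N_i-b_i$ trials.*

Only erasures at level $i$ change $\Pi_i$. The run makes at most $b_i$ erasures, and by (E3) each adds at most $\Pi/b_i$. This proves the first assertion.

The second is clear if the run erases $b_i$ trials. Otherwise, every kept trial violates (E2) or (E3).

Suppose a trial is kept at stage $s$. All numbers entering $A$ during the rest of the run exceed $s$, and so do the markers of its later trials. The computations present at stage $s$ therefore persist, with uses below those markers. It follows that the sets $Y$ of the run's kept trials are pairwise disjoint.

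So at most $b_i$ kept trials violate (E2). Since counters never decrease and $\Pi_i\le2\Pi$ throughout the run, at most $2\lambda_ib_i$ violate (E3). The total is at most $(2\lambda_i+1)b_i=N_i-b_i$.

**Claim 3.** *$A$ is not low for $K$.*

Say that a request $u$ *survives* if no number $\le u$ enters $A$ after $u$ is chosen. The surviving $e$-requests are $A$-c.e., uniformly in $e$. A request chosen during a trial that is later erased does not survive.

By Claim 2, a level $i$ run has at most $N_i-b_i+1$ unerased trials. These are the kept trials and possibly a last trial that is never closed. By Claim 1 and (10), at most $4^{-e}M_e$ of the $e$-requests survive.

Give each surviving $e$-request weight $2^e/M_e$. The total weight is at most $2$. By the coding theorem relative to $A$, there is $\gamma>0$, independent of $e$, such that
$$2^{-K^A(u)}\ge\gamma\,2^e/M_e$$
for every surviving $e$-request $u$.

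Let $u_e$ be the marker of the permanent trial at level $\max G_e$. After it is chosen, only larger markers enter $A$, so it survives. Its trial is never ready, so $2^{-K(u_e)}\le1/M_e$. Hence $K(u_e)-K^A(u_e)\ge e+\log\gamma$, which is unbounded.

**Claim 4.** *$A$ is $h_f$-JT.*

Let $T_n$ contain every value that $J^A(n)$ takes at some stage. Then $|T_n|$ is at most one more than the number of erasures with $n\in Y$.

Let $n\in Z_i$. By (E2), there are no such erasures at levels greater than $i$. There are at most $r_1+\dots+r_i\le2r_i$ at smaller levels. There are $c(n)$ at level $i$, where $c(n)$ now denotes the final value.

By Claims 1 and 2, $p_n\lambda_i^{c(n)}\le\Pi_i\le2^{r_i+1}$. Together with (9), this gives
$$|T_n|\le\frac{\log n}{\log\lambda_i}+O\big((\log\log n)^2\big).$$

Fix $e$ and put $n=2^e(2x+1)$. As $x\le n<b_{i+1}$, we have $\log\lambda_i\ge f(x)+1$. So $\Phi_e^A$ has a trace of size at most
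$$\frac{\log x}{f(x)+1}+O\big((\log\log x)^2\big).$$
This is eventually below $\log x/f(x)$, because $\log x/\big(f(x)(f(x)+1)\big)$ grows faster than $(\log\log x)^2$.

Claims 3 and 4 prove the theorem. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* (a) Apply Theorem 1 with the order $\lceil2\log(n+2)\rceil$. The terms of the resulting series are eventually below $1$, so $|T_n|\le\lceil2\log(n+2)\rceil/\log\lambda$ for almost all $n$. Since $\lambda$ is arbitrary, every low for random set is $\varepsilon\log n$-JT for every $\varepsilon>0$.

Conversely, suppose Turetsky's set is $h$-JT for an order $h$. Then $\sum_n2^{-dh(n)}<\infty$ for some $d>0$. By monotonicity, $n2^{-dh(n)}$ is bounded. Thus $h(n)\ge(\log n)/d-O(1)$.

(b) For rational $c\in(0,1]$, take $f(n)=c^{-1}\log\max(2,\log^*n)$. Then $2^{-f(t_i)}=i^{-1/c}$ for $i\ge2$, and this is summable iff $c<1$. Apply Theorem 2. The remaining values of $c$ follow by monotonicity in the bound.

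(c) Let $B$ be Turetsky's set, and let $A$ be the c.e. set obtained in (b) for $c=1$. By the proof of (a), every order at which $B$ is jump traceable eventually exceeds $\log n/\log\log^*n$. ∎

*Proof of Corollary 4.* For $B\le_T0'$ we have $0'\oplus B\equiv_T0'$. So, by [KH, Theorem 3.2], $B$ is positive-measure dominating iff $0'\oplus B\le_{LR}B$. This is the full relativization to $B$ of the statement that $0'$ is low for random. Relativizing Theorem 1 and Corollary 3 now gives every assertion except the last.

The construction of Section 5 relativizes uniformly. For $c=1$ it yields a c.e. operator $W$ with two properties, for every $X$. First, $X\oplus W^X\not\le_{LR}X$. Second, every $(X\oplus W^X)$-partial computable function has an $X$-c.e. trace eventually bounded by $\log n/\log\log^*n$.

The pseudojump inversion theorem [JS] states that for every c.e. operator $W$ there is a c.e. set $B$ with $B\oplus W^B\equiv_T0'$. This $B$ is the required counterexample. ∎

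## 7. Proof of Theorem 5

In Section 4, the oracle $A$ reads labels from the first trace. It cannot do so when that trace is only $B$-c.e., a difficulty discussed in [GNT]. We show that the difficulty cannot be overcome. The following argument works for any Turing functional $J$.

Fix a computable $v:\omega\to\{1/k:k\ge1\}$ taking each value infinitely often, and put $v(X)=\sum_{x\in X}v(x)$. When used as a set, a string $\sigma$ stands for $\{x:\sigma(x)=1\}$.

A *condition* is a pair $U=(\sigma,q)$ with $q$ rational and $v(\sigma)<q\le1$. Its *stem* is $\sigma$, and
$$[U]=\{X\succ\sigma:v(X)\le q\}\ne\emptyset.$$
A condition $(\tau,q')$ *extends* $U$ if $\tau\succeq\sigma$ and $q'\le q$.

Say that $U$ *decides* $n$ if either $J^\sigma(n)$ converges, or $J^X(n)$ diverges for all $X\in[U]$. Decisions persist under extension.

Every condition $(\sigma,q)$ has an extension deciding a given $n$. Indeed, choose a rational $q'$ with $v(\sigma)<q'<q$. If $J^X(n)$ converges for some $X\in[(\sigma,q')]$, use $(\tau,q)$ for a sufficiently long $\tau\prec X$. Otherwise use $(\sigma,q')$.

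For a finite list $\mathcal U$ of conditions, let $\kappa_n(\mathcal U)$ be the number of distinct values $J^\sigma(n)$ given by its stems, plus the number of its members that do not decide $n$. Clearly $\kappa_n(\mathcal U)\le|\mathcal U|$. Call $\mathcal U$ *thin* if $\kappa_n(\mathcal U)\le H(n)$ for all $n$.

**Lemma 8.** *Let $\mathcal U$ be thin, $U\in\mathcal U$, and $C>0$. Then $U$ can be replaced by finitely many extensions with longer stems, so that the union of their stems has weight greater than $C$ and the resulting list is thin.*

*Proof.* Let $U=(\sigma,q)$. Choose positive integers $k,L,n_0$, in that order, with
$$v(\sigma)+2/k<q,\qquad L>2Ck,\qquad H(n_0)\ge|\mathcal U|+L+1.$$
Put $R=2n_0$ and $\eta=1/(kR)$. Choose $n_1\ge n_0$ with $H(n_1)\ge|\mathcal U|+RL$.

In $R$ rounds we build strings $\sigma=\sigma_0\prec\dots\prec\sigma_R$ with $v(\sigma_j)\le v(\sigma)+2j\eta$.

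In round $j<R$, consider the infinitely many $x\ge|\sigma_j|$ of weight $\eta$ that were not selected in earlier rounds. For each, choose an extension $U_x$ of $(\sigma_j,v(\sigma_j)+2\eta)$ that decides all $n<n_1$ and whose stem $\tau_x$ contains $x$. Each $U_x$ extends $U$. Define the *type* of $x$ to be
$$\{n<n_1:J^{\tau_x}(n)\text{ converges and }J^{\sigma_j}(n)\text{ does not}\}.$$
There are finitely many types, so we can select $L+1$ numbers $x$ of a common type $Y_j$. Let the stem $\tau_x$ of one of them be $\sigma_{j+1}$. Call the conditions of the other $L$ the *side conditions* of round $j$.

Since $J^{\sigma_{j+1}}$ converges on $Y_j$, the sets $Y_j$ are pairwise disjoint. So at least $R-n_0=R/2$ rounds satisfy $Y_j\cap[0,n_0)=\emptyset$. Replace $U$ by the side conditions of those rounds. The union of their stems has weight at least
$$(R/2)L\eta=L/(2k)>C.$$

It remains to check thinness. For $n\ge n_1$, the new list has at most $|\mathcal U|+RL\le H(n)$ members.

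Now let $n<n_1$. Every new condition decides $n$. If the stem of a side condition from round $j$ gives a value at $n$, then either $n\in Y_j$, or that value is $J^{\sigma_j}(n)=J^{\sigma_R}(n)$. As $n$ belongs to at most one $Y_j$, the new conditions give at most $L+1$ values. This suffices for $n\ge n_0$.

For $n<n_0$, the new conditions give at most one value. If $U$ did not decide $n$, its removal compensates for that value. If $U$ did decide $n$, no new value appears. In both cases $\kappa_n$ does not increase. ∎

Start with the thin list $\mathcal U_0$ whose only member has empty stem and $q=1$. Obtain $\mathcal U_{e+1}$ by applying Lemma 8 with $C=2^e$ to each member of $\mathcal U_e$ in turn.

Let $T_n$ be the set of all values $J^\sigma(n)$ given by stems in these lists. The values given by $\mathcal U_e$ are also given by $\mathcal U_{e+1}$, so thinness implies $|T_n|\le H(n)$. Put
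$$B=\{\langle n,y\rangle:y\in T_n\},\qquad Q_e=\{x:2^{-K^B(x)}\ge2^{-e}v(x)\}.$$
Then $v(Q_e)\le2^e$.

We can therefore choose conditions $U_e\in\mathcal U_e$ such that $U_{e+1}$ is one of the replacements of $U_e$ and its stem is not a subset of $Q_e$. Let $A$ be the union of these stems. Then $(T_n)$ is a $B$-c.e. trace for $J^A$ bounded by $H$. Moreover, $v(A)\le1$, and $A\not\subseteq Q_e$ for every $e$.

By the coding theorem relative to $A$, we have $v(x)=O(2^{-K^A(x)})$ for $x\in A$. If $A\le_{LR}B$, fact 4 would give $v(x)=O(2^{-K^B(x)})$ for $x\in A$. Then $A\subseteq Q_e$ for some $e$, a contradiction. So $A\not\le_{LR}B$.

Finally, there are only countably many orders, so we may choose $H$ eventually below each of them. For any given order, replacing finitely many $T_n$ by suitable singletons yields a trace bounded by that order. Thus $A\le_{SJT}B$. ∎
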